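# Biased sandpiles and near-critical spanning forests

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Abelian sandpile on $\mathbb Z^d$, $d\ge2$, when topplings push grains in a preferred direction. (a) For every finite-range toppling rule with nonzero drift, we determine up to constants the tails of the radius, area and size of an avalanche. They are those of the fully directed model of Dhar and Ramaswamy, including a logarithmic correction when $d=3$. (b) The same tails hold for the past of a vertex in the drifted spanning forest. (c) In the plane we give two-sided estimates for waves which are uniform in the bias, and so describe the whole crossover from isotropic to directed behaviour. The proofs go through the drifted forest which underlies near-critical dimers. The uniform estimates use an exact Girsanov identity which trades the drift for a mass.

## 1 Introduction

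Soon after Bak, Tang and Wiesenfeld [BTW] introduced the sandpile, Kadanoff, Nagel, Wu and Zhou [KNWZ] proposed to sort such models into universality classes. Their simulations indicated that a preferred direction of flow changes the class. In the same year Dhar and Ramaswamy [DR] solved the *fully directed* model, in which grains only move forward.

That solution uses two special features: a site topples at most once in an avalanche, and the stationary heights are independent. Both are lost when grains can also move against the flow. One nevertheless expects that any bias, however weak, produces the Dhar–Ramaswamy exponents at large scales. Tsuchiya and Katori [TK] confirmed this for the mean avalanche size in dimensions one and two. To our knowledge, the tails have not been determined in $d\ge 2$ for any biased rule that allows repeated topplings.

In this paper we determine them for all finite-range rules. Our estimates for weak bias in the plane use an identity from the work of Berestycki and Haunschmid-Sibitz [BH] on the drifted dimer model of Chhita [Chh]. There a perturbation of a critical model is read as a drift in Wilson's algorithm, and an exact Girsanov identity converts this drift into a mass. The same drifted forest governs the biased sandpile. The mass gives the length beyond which the bias is felt, and we follow the forest to all scales beyond that length.

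### 1.1 Biased sandpile model

A **toppling rule** is a finitely supported function $a:\mathbb Z^d\to\{0,1,2,\dots\}$ with $a(0)=0$, whose support spans $\mathbb R^d$. Set
$$N=\sum_y a(y),\qquad v=\frac1N\sum_y y\,a(y),\qquad \lambda=|v|.$$
The rule is **biased** if $v\neq0$. The model of [DR] is the rule $a=1_{\{e_1,\dots,e_d\}}$.

Let $\Lambda\ni0$ be finite. A configuration on $\Lambda$ is stable if every site has fewer than $N$ grains. An unstable site $x$ topples by sending $a(y)$ grains to $x+y$ for each $y$. Grains leaving $\Lambda$ are lost. Adding a grain at a uniform site and stabilising defines a Markov chain. Its stationary law $\mathbb P_\Lambda$ is uniform on the set $\mathcal R_\Lambda$ of recurrent configurations.

Sample a configuration from $\mathbb P_\Lambda$, add a grain at $0$ and stabilise. We write $\mathrm{Size}$ for the number of topplings, $\mathrm{Area}$ for the number of sites which topple, and $\mathrm{Rad}$ for the largest norm of such a site. All three are zero if nothing topples.

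### 1.2 Waves and spanning forests

Following [IKP], we split the avalanche into **waves**. If $0$ is unstable, topple it once and then stabilise $\Lambda\setminus\{0\}$. The sites which toppled form the wave $W_1\ni0$. If $0$ is unstable again, repeat to obtain $W_2$, and so on.

Let $S$ be the random walk with step law $a/N$, and $\hat S$ its reversal. Their laws are $P_x$ and $\hat P_x$. Let $G$ be the Green function of $S$, and $G_\Lambda$ that of $S$ killed on leaving $\Lambda$.

A **forest** on a finite set $D$ is a map $F:D\to\mathbb Z^d$ under which every orbit leaves $D$. The orbit of $x$, up to its exit, is the branch of $x$. We give $F$ probability proportional to $\prod_{x\in D}a(x-F(x))$. Wilson's algorithm [Wil] samples this law. It runs copies of $\hat S$ from the points of $D$, in any order, stops each on $D^c$ or on the earlier branches, and erases loops.

Take $D=\Lambda\setminus\{0\}$, and let $T$ consist of $0$ and the sites whose branch ends at $0$.

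**Proposition 1.1.** *For every set $A$,*
$$\nu(A):=N\sum_{k\ge1}\mathbb P_\Lambda(W_k=A)=G_\Lambda(0,0)\,\mathbb P(T=A).$$
*A wave which omits some $z$ with $a(-z)>0$ is the last wave of its avalanche.*

For symmetric rules this is due to [IKP]; see also [JR], and [DM, BHJ] for last waves. We regard $\nu$ as a measure on sets $W$. By Wilson's algorithm,
$$\nu(x\in W)=G_\Lambda(0,0)\,\hat P_x(\text{hit $0$ before leaving }\Lambda)=G_\Lambda(0,x).\tag{1.1}$$

### 1.3 Main results

**Theorem 1.2.** *Let $d\ge2$ and let $a$ be a biased rule. For all $r,s\ge2$, and all finite $\Lambda$ containing a sufficiently large ball about $0$ (depending on $a,r,s$),*
$$\mathbb P_\Lambda(\mathrm{Rad}\ge r)\asymp\begin{cases}r^{-1/2}&d=2,\\ r^{-1}\log r&d=3,\\ r^{-1}&d\ge4,\end{cases}$$
$$\mathbb P_\Lambda(\mathrm{Area}\ge s)\asymp\mathbb P_\Lambda(\mathrm{Size}\ge s)\asymp\begin{cases}s^{-1/3}&d=2,\\ (s^{-1}\log s)^{1/2}&d=3,\\ s^{-1/2}&d\ge4.\end{cases}$$
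*The constants depend only on $a$. The upper bounds hold for every finite $\Lambda$, and the lower bounds hold for the last wave alone.*

The **past** of $0$ in the forest on $\Lambda$ is the set of sites whose branch contains $0$.

**Corollary 1.3.** *The radius and the cardinality of the past of $0$ satisfy the same estimates as $\mathrm{Rad}$ and $\mathrm{Area}$.*

On the square lattice and the directed triangular lattice, this forest is the Temperleyan tree of [BH], now with a fixed drift.

### 1.4 Exact Girsanov identity; the near-critical crossover

Theorem 1.2 does not say at what scale a weak bias takes over. To answer this in the plane, consider the rules
$$a(\pm e_i)=M\pm k_i,\qquad |k_i|\le M/2,\qquad i=1,2.\tag{1.2}$$
Here $v=(k_1,k_2)/(2M)$, and the second moment matrix of a step is $\frac12 I$.

Put $\alpha_i=\operatorname{artanh}(2v_i)$, so that the step $\pm e_i$ has probability $e^{\pm\alpha_i}/(4\cosh\alpha_i)$. Multiplying along a path $\gamma=(x_0,\dots,x_n)$ gives
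$$P_{x_0}(\gamma)=e^{\langle\alpha,x_n-x_0\rangle}(1-\rho)^nP^{\rm sym}_{x_0}(\gamma),\qquad 1-\rho=\frac12\sum_{i=1}^2\frac1{\cosh\alpha_i},\tag{1.3}$$
where $P^{\rm sym}$ is the symmetric walk with step weights $1/\cosh\alpha_i$. This is the constant drift case of the identity in [BH, Section 2.4]. Up to a factor depending only on the endpoints, the drift is a killing probability $\rho\asymp\lambda^2$.

Since $|\alpha|\le3\lambda$ and $1/\cosh\alpha_i\ge e^{-4\lambda^2}$, we obtain a comparison with simple random walk, valid for both $S$ and $\hat S$:
$$P_{x_0}(\gamma)\ge \exp\big(-3\lambda|x_n-x_0|-4\lambda^2n\big)\,4^{-n}.\tag{1.4}$$

For $\theta>0$, let $f_\theta(u)=\log(e/u)$ when $u\le1$, and $f_\theta(u)=u^{-\theta}$ when $u\ge1$.

**Theorem 1.4.** *For every biased rule (1.2), all $r,s\ge1$, and all finite $\Lambda$ containing a sufficiently large ball about $0$,*
$$\nu\Big(\max_{x\in W}|x|\ge r\Big)\asymp f_{1/2}(\lambda r),\qquad \nu(|W|\ge s)\asymp f_{1/3}(\lambda^2s).$$
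*The constants are absolute.*

Note that $f_{1/2}(u)\asymp e^uK_0(u)$, with $K_0$ the modified Bessel function. The crossover function for the radius is thus the massive Green function multiplied by the endpoint factor of (1.3). The directed exponents take over at the correlation length $1/\lambda$.

### 1.5 Comments and open problems

1. Theorem 1.4 counts waves. For whole avalanches it gives only upper bounds. Matching estimates uniform in $\lambda$ would involve the avalanche exponents of the isotropic planar model, which we do not determine.

2. We do not obtain asymptotic constants. We expect that a large avalanche contains a single large wave, and that in the plane this wave is described by the Brownian web.

3. It would be interesting to have a version of Theorem 1.4 for $d=3$.

For the isotropic model, bounds on the exponents were proved in [BHJ], and Hutchcroft [Hut2] determined them for $d\ge5$. See [LLS] for recent work in $d=3$, and [Bou] for the finiteness of planar avalanches. Drifted forests on $\mathbb Z^d$ were studied in [Mar].

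Two of our arguments adapt existing ones. The recursion in Section 3.2 is a non-reversible form of Hutchcroft's interlacement argument [Hut1, Hut2]. The use of finer and finer nets in Section 4.2 comes from Schramm's finiteness theorem [Sch]; see also [BLR].

### 1.6 Notation and scaling

Let $R$ be an integer bounding the length of the steps. We write $x_\parallel=\langle x,v\rangle/\lambda$, and in the plane $x_\perp$ is the orthogonal coordinate. In Section 3 we permute and reflect coordinates so that $v_1>0$, and call $x_1$ the **level** of $x$. Set
$$\kappa(n)=n\Big/\sum_{k=1}^nk^{-(d-1)/2}.$$
This is of order $\sqrt n$, $n/\log(n+1)$ and $n$ for $d=2$, $d=3$ and $d\ge4$ respectively. It is nondecreasing, and $\kappa(3n)\le3\kappa(n)$. The constants $c,C$ may depend on $a$ in Section 3, and are absolute in Section 4.

**Organisation of the paper.** Section 2 proves Proposition 1.1, Section 3 proves Theorem 1.2 and Corollary 1.3, and Section 4 proves Theorem 1.4. The appendices contain the random walk estimates.

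## 2 Burning bijection; proof of Proposition 1.1

Let $\Delta_\Lambda(x,y)=N1_{x=y}-a(y-x)$ for $x,y\in\Lambda$. For $B\subset\mathbb Z^d$ let $\iota_B(x)=\sum_{y\in B}a(x-y)$. We use the following facts from [Dha] and [HLM+, Sections 2 and 4].

* We have $|\mathcal R_\Lambda|=\det\Delta_\Lambda$. Adding a grain at a given site and stabilising permutes $\mathcal R_\Lambda$.
* The expected number of topplings at $x$ is $\Delta_\Lambda^{-1}(0,x)=G_\Lambda(0,x)/N$.
* Declare $\Lambda^c$ burnt, and burn $x$ when $\eta(x)+\iota_B(x)\ge N$, where $B$ is the current burnt set. A stable $\eta$ is recurrent if and only if all of $\Lambda$ burns. This test applies because every site of $\mathbb Z^d$ has in-degree and out-degree $N$.

*Proof of Proposition 1.1.* No site topples twice in a wave, since the first to do so would have received at most $N$ grains on top of a stable height. The origin holds exactly $N$ grains before the first wave. After a wave $W$ it holds $\iota_W(0)\le N$ grains. So it holds exactly $N$ before every wave, and $W$ is the last wave exactly when it omits some $z$ with $a(-z)>0$.

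Suppose $\eta\in\mathcal R_\Lambda$ has at least $k$ waves. Let $\zeta$ be the configuration on $D=\Lambda\setminus\{0\}$ just before the $k$-th wave. The restriction of $\eta$ to $D$ passes the burning test on $D$. Each wave adds grains to $D$ and stabilises, so $\zeta\in\mathcal R_D$.

The map $(\eta,k)\mapsto\zeta$ is injective. Indeed, $\zeta$ determines the outcome of the avalanche, hence $\eta$. It also determines the number of remaining waves, hence $k$. By Cramer's rule, the number of pairs $(\eta,k)$ is
$$|\mathcal R_\Lambda|\,\Delta_\Lambda^{-1}(0,0)=\det\Delta_D=|\mathcal R_D|.$$
The map is therefore a bijection onto $\mathcal R_D$, and $|\mathcal R_D|/|\mathcal R_\Lambda|=G_\Lambda(0,0)/N$.

It remains to show that the wave $W$ of a uniform $\zeta\in\mathcal R_D$ has the law of $T$. We count as in the bijection of Majumdar and Dhar [MD], burning in two phases. First declare only $A_0=\{0\}$ burnt, and let $A_j\subset D$ be the set burnt in round $j$. The union of these sets is $W$. Then declare $A_0'=\Lambda^c$ burnt as well, and let $A'_j$ be the set burnt in round $j$ of this second phase.

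Write $A_{<j}=\bigcup_{i<j}A_i$, and similarly $A'_{<j}$. The configurations which produce given layers are exactly those satisfying, for all $j\ge1$,
$$N-\iota_{A_{<j}}(x)\le\zeta(x)<N-\iota_{A_{<j-1}}(x)\qquad(x\in A_j),$$
$$N-\iota_{W\cup A'_{<j}}(x)\le\zeta(x)<N-\iota_{W\cup A'_{<j-1}}(x)\qquad(x\in A'_j).$$
Their number is
$$\prod_{j\ge1}\ \prod_{x\in A_j}\iota_{A_{j-1}}(x)\prod_{x\in A'_j}\iota_{A'_{j-1}}(x).$$
This is also the total weight of the forests in which $A_j$ is the $j$-th generation from $0$ and $A_j'$ is the $j$-th generation from $\Lambda^c$. Summing over the layers with $W=A$ finishes the proof. ∎

## 3 Avalanche exponents; proof of Theorem 1.2

### 3.1 Capacity and excursions

For finite $K$, let $e_K(x)=\hat P_x(\text{no return to }K)$ and $\operatorname{Cap}(K)=\sum_{x\in K}e_K(x)$. Reversing the paths from $K$ to $K$ shows that $S$ and $\hat S$ define the same capacity. The last exit decomposition gives
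$$\hat P_y(\text{hit }K)=\sum_{x\in K}G(x,y)\,e_K(x).\tag{3.1}$$
The next lemma is proved in Appendix A.

**Lemma 3.1.** *There is $\varepsilon_0>0$ such that the following hold for $k\in\mathbb Z$, $n\ge R$ and $r\ge1$.*

*(i) We have*
$$\sum_{y_1=k}G(0,y)\le C,\qquad \sum_{y_1<n}G(0,y)\le Cn,\qquad \sum_{|y|\ge r,\ y_1<\varepsilon_0r}G(0,y)\le Ce^{-cr}.$$

*(ii) If $\gamma$ is a path from a level at least $n$ to the origin, with steps of length at most $R$, then $\operatorname{Cap}(\gamma\setminus\{0\})\ge c\kappa(n)$.*

*(iii) $E_0\operatorname{Cap}(S[0,n])\le C\kappa(n)$.*

Let $\hat p$ be the transition kernel of $\hat S$. For finite $D$, define the **excursion measure**
$$\mathcal E=\sum_{y\in D}b(y)\hat P_y,\qquad b(y)=\sum_{x\notin D}\hat p(x,y),$$
where paths are stopped on leaving $D$. To **overwrite** a forest by an excursion means to replace $F(x)$, at each visited $x\in D$, by the site which follows the last visit to $x$.

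**Lemma 3.2.** *(i) The excursions ending at a given site outside $D$ have mass at most $1$.*

*(ii) The excursions visiting $K\subset D$ have mass at least $\operatorname{Cap}(K)$. This mass tends to $\operatorname{Cap}(K)$ as $D\uparrow\mathbb Z^d$. In particular $\operatorname{Cap}$ is increasing.*

*(iii) Overwriting by an independent excursion of law $\mathcal E/|\mathcal E|$ preserves the law of the forest.*

*Proof.* Since $\hat p$ is doubly stochastic, the $\mathcal E$-integral of the number of visits to any $x\in D$ equals $1$. The mass of excursions ending at $z$ is therefore $\sum_{x\in D}\hat p(x,z)\le1$. By decomposing at the last visit, the mass in (ii) is
$$\sum_{x\in K}\hat P_x(\text{leave $D$ before returning to }K).$$
This proves (i) and (ii).

Part (iii) is the Markov chain tree theorem [AT], whose argument we recall. Collapse $D^c$ to one vertex $\partial$, keeping parallel edges, and let $\partial$ jump to $y$ with probability proportional to $b(y)$. This defines an irreducible chain. It acts on spanning trees oriented towards a root: move the root along an edge, add that edge, and delete the edge leaving the new root.

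Weight a tree by the product of its transition probabilities. The predecessors of a tree $\mathsf t$ are obtained by adding an edge $e$ leaving its root and deleting the edge which enters the root in the resulting cycle. That predecessor contributes the weight of $\mathsf t$ times the probability of $e$. Summing over $e$ shows that the weights are invariant.

Observe this process only when the root is $\partial$. The weights of the trees rooted at $\partial$ are then invariant, and one step is exactly an overwriting. ∎

### 3.2 Upper bound

Let $u(n)$ be the supremum, over all finite $\Lambda\ni0$, of the probability that $T$ contains a site of level at least $n$.

**Proposition 3.3.** $u(n)\le C/\kappa(n)$.

*Proof.* Fix $\Lambda$, $n\ge R$ and $t>0$, and let $F_0$ be the forest on $D=\Lambda\setminus\{0\}$. Overwrite it successively by independent excursions, whose number is Poisson with mean $t|\mathcal E|$. By Lemma 3.2, the result $F_1$ has the same law as $F_0$, and with probability at least $1-t$ no excursion ends at $0$.

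Suppose that none does. In $F_1$, a visited site points to a visited site or to the endpoint of an excursion. So no visited site belongs to $T(F_1)$. Every branch of $T(F_1)$ is therefore unvisited, and is a branch of $T(F_0)$.

Suppose also that $T(F_1)$ contains a site $y$ of level at least $3n$. Its branch passes through a site $x$ with level in $[n,n+R)$. Let $\gamma$ be the $F_0$-branch of $x$. Three events then occur:

* $\gamma$ ends at $0$;
* no excursion visits $\gamma\setminus\{0\}$;
* the $F_0$-branch of some site of level at least $x_1+n$ first meets $\gamma$ at $x$.

For fixed $x$, the first event has probability at most $G(0,x)$, by (1.1). Given $F_0$, the second has probability at most $e^{-ct\kappa(n)}$, by Lemmas 3.1(ii) and 3.2(ii).

Given $\gamma$, the rest of $F_0$ is the forest on $D\setminus\gamma$. The sites whose branch first meets $\gamma$ at $x$ form the tree $T$ for the domain $(D\setminus\gamma)\cup\{x\}$ with origin $x$. Hence the third event has conditional probability at most $u(n)$.

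Summing over $x$ with Lemma 3.1(i) gives
$$u(3n)\le t+Ce^{-ct\kappa(n)}u(n).$$
Choose $t=C_0/\kappa(n)$, with $C_0$ so large that $Ce^{-cC_0}\le1/6$. Then
$$\kappa(3n)u(3n)\le3C_0+\tfrac12\kappa(n)u(n).$$
So $\kappa(n)u(n)$ is bounded along $n=3^jR$, and by monotonicity for all $n$. ∎

### 3.3 Lower bound

Fix $z$ with $a(-z)>0$ and $z_1<0$. Such a site exists because $v_1>0$. Let $\Sigma_n=\{x:n\le x_1\le2n\}$ and $V=|T\cap\Sigma_n|$.

**Proposition 3.4.** *There is $\varepsilon>0$ such that, for $n\ge R$ and $\Lambda$ containing a large enough ball,*
$$\mathbb P\big(z\notin T,\ V\ge\varepsilon n\kappa(n)\big)\ge c/\kappa(n).$$

*Proof.* Put $Y=V1_{z\notin T}$. Run Wilson's algorithm first from $z$ and then from $x\in\Sigma_n$. With probability at least $c$, the walk from $z$ stays at negative levels forever. Therefore
$$\mathbb EY\ge c\sum_{x\in\Sigma_n}\hat P_x\big(\text{hit $0$ before leaving }\Lambda\cap\{y:y_1\ge0\}\big).$$

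The sum increases as $\Lambda\uparrow\mathbb Z^d$. By reversal, its limit is at least the expected time which $S$, started at $0$, spends in $\Sigma_n$ before returning to a level at most $0$. With positive probability $S$ never returns to such a level, and it then visits $\Sigma_n$ at least $\lfloor n/R\rfloor$ times. So $\mathbb EY\ge c_1n$ for large $\Lambda$.

For the second moment, let $\gamma_x$ be the branch of $x$. On $\{x\in T\}$, Wilson's algorithm, (3.1) and Lemma 3.1(i) give
$$\mathbb E[V\mid\gamma_x]\le\sum_{y\in\Sigma_n}\hat P_y(\text{hit }\gamma_x)\le Cn\operatorname{Cap}(\gamma_x).$$
The branch is contained in the range of the walk which generates it. Summing over $x\in\Sigma_n$ and reversing this walk, we get
$$\mathbb EV^2\le Cn\sum_{k\ge0}E_0\big[1_{S_k\in\Sigma_n}\operatorname{Cap}(S[0,k])\big].$$

The terms with $k\le4n/v_1$ sum to at most $Cn\kappa(n)$, by Lemma 3.1(iii). For larger $k$, the capacity is at most $k+1$, and $P_0(S_k\in\Sigma_n)\le e^{-ck}$ by Hoeffding's inequality. Thus $\mathbb EV^2\le Cn^2\kappa(n)$.

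By Proposition 3.3, $\mathbb P(Y>0)\le C/\kappa(n)$. For small $\varepsilon$, the event $\{Y<\varepsilon n\kappa(n)\}$ therefore contributes at most $c_1n/2$ to $\mathbb EY$. The Cauchy–Schwarz inequality now gives
$$\mathbb P\big(Y\ge\varepsilon n\kappa(n)\big)\ge\frac{(c_1n/2)^2}{\mathbb EV^2}\ge\frac c{\kappa(n)}.\qquad∎$$

### 3.4 Proof of the main statement

*Proof of Theorem 1.2.* Note that $1\le G_\Lambda(0,0)\le C$. By Propositions 1.1 and 3.3, the probability that some wave reaches level $n$ is at most $C/\kappa(n)$. Combining this with (1.1) and Lemma 3.1(i), we find
$$\mathbb P_\Lambda(\mathrm{Rad}\ge r)\le\frac{C}{\kappa(\lceil\varepsilon_0r\rceil)}+Ce^{-cr},\qquad \mathbb P_\Lambda(\mathrm{Size}\ge s)\le\frac C{\kappa(n)}+\frac{Cn}s .$$
The second bound uses Markov's inequality for the number of topplings below level $n$.

Conversely, a wave omitting $z$ is a last wave, and an avalanche has at most one last wave. Propositions 1.1 and 3.4 thus show that, with probability at least $c/\kappa(n)$, the last wave has radius at least $n$ and at least $\varepsilon n\kappa(n)$ sites.

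For the radius, take $n\asymp r$. For the area and the size, use $\mathrm{Area}\le\mathrm{Size}$ and choose $n$ with $n\kappa(n)\asymp s$. This means $n\asymp s^{2/3}$, $(s\log s)^{1/2}$ or $s^{1/2}$, according as $d=2$, $d=3$ or $d\ge4$. In each case $1/\kappa(n)\asymp n/s$ is the stated order. ∎

*Proof of Corollary 1.3.* A forest on $\Lambda$ in which the past of $0$ is $A$ consists of a forest on $\Lambda\setminus\{0\}$ with $T=A$, together with an arrow from $0$ to a site outside $A$. By the matrix-tree theorem, its probability is
$$\frac{G_\Lambda(0,0)}N\,\iota_{A^c}(0)\,\mathbb P(T=A).$$
Since $1_{z\notin A}\le\iota_{A^c}(0)\le N$, the preceding proof applies. ∎

## 4 Near-critical crossover; proof of Theorem 1.4

We now consider the rules (1.2). For a width $w\ge1$, define
$$L(w)=\max(w,\lambda w^2),\qquad B_w=\{x\in\mathbb R^2:|x_\parallel|\le L(w),\ |x_\perp|\le w\},\qquad \Phi(w)=f_1(\lambda w).$$
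The box $B_w$ is the region explored by the walk in time $w^2$. It is a square below the correlation length and is elongated above it. Let
$$J_w=\{x\in\mathbb Z^2:2L(w)<x_\parallel\le20L(w),\ |x_\perp|\le20w\},$$
so that $|J_w|\asymp wL(w)$.

### 4.1 Uniform estimates for the drifted walk

**Lemma 4.1.** *We have $G(0,0)\le C\Phi(1)$. For $w\ge1$,*
$$\sup_{x\notin B_w}G(0,x)\le C\Phi(w),\qquad\sum_{x\in J_w}G(0,x)\ge c\,\Phi(w)|J_w|.$$

*Proof.* The upper bounds are proved in Appendix A.

For the lower bound, suppose first that $\lambda w\le1$. Let $x\in J_w$ and $800w^2\le n\le1600\lambda^{-2}$, with $n$ of the parity of $x$. Then $|x|^2\le n$, so simple random walk is at $x$ at time $n$ with probability at least $c/n$. The Girsanov factor in (1.4) is bounded below, and hence $P_0(S_n=x)\ge c/n$. Summing over $n$ gives $G(0,x)\ge c\Phi(w)$.

Suppose next that $\lambda w>1$. For $10w^2\le n\le12w^2$, Chebyshev's inequality gives $|S_n-nv|\le7w$ with probability at least $3/4$. On this event $S_n\in J_w$. The sum is therefore at least $cw^2\asymp\Phi(w)|J_w|$. ∎

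The next estimate is proved in Appendix B, again using (1.4). Let $H_w=B_w-4L(w)v/\lambda$, a copy of $B_w$ lying downstream for $\hat S$.

**Lemma 4.2.** *There are $w_*\ge2$ and $c\in(0,1)$ with the following property. Let $w\ge w_*$ and $z\in\mathbb Z^2$. Let $\Gamma$ be a lattice path with a vertex in $z+H_w$ and a vertex outside $z+12B_w$. Then*
$$\hat P_z(\text{hit $\Gamma$ before leaving }z+12B_w)\ge c.$$

### 4.2 Confinement of waves

**Proposition 4.3.** *If $w\ge1$ and $\Lambda\supset20B_w\cap\mathbb Z^2$, then $\nu(W\not\subset2B_w)\le C\Phi(w)$.*

*Proof.* If $w<w_*$, it suffices to note that $\nu$ has total mass $G_\Lambda(0,0)\le C\Phi(1)$. So assume $w\ge w_*$.

Let $\|\cdot\|$ be the norm with unit ball $B_w$. Put $w_j=2^{-j}w$, and let $m$ be the largest $j$ with $w_j\ge w_*$. Observe that
$$B_{w_j}\subset2^{-j}B_w,\qquad L(w_j)\ge4^{-j}L(w).$$
Define the shells
$$U_j=\{x:r_j<\|x\|\le r_{j+1}\},\qquad r_j=2-2^{-j/2}.$$

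For $0\le j\le m$, tile the plane by translates of $\frac12B_{w_j}$, and pick a lattice point in each tile contained in $U_j$. The resulting set $\mathcal V_j$ has at most $C8^j$ points. It meets every translate of $H_{w_j}$ contained in $U_j$.

Let $\mathcal V_{m+1}$ be the set of sites outside $2B_w$ having a neighbour in $2B_w$. It has at most $Cw^3\le C8^m$ points.

Run Wilson's algorithm on $\Lambda\setminus\{0\}$ from $\mathcal V_0,\mathcal V_1,\dots,\mathcal V_{m+1}$, in this order. If $T\not\subset2B_w$, then $T$ meets $\mathcal V_{m+1}$, so one of these walks is stopped at $0$. We bound the probability that a given walk is the first to be stopped there.

By (1.1) and Lemma 4.1, a walk at a site outside $B_w$ hits $0$ before leaving $\Lambda$ with probability at most
$$\pi:=C\Phi(w)/G_\Lambda(0,0).$$
This bound applies to every starting point, and we use it as it stands for $\mathcal V_0$.

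Consider now a walk from $\mathcal V_{j+1}$, and condition on a history in which no earlier walk was stopped at $0$. Every point of $\mathcal V_j$ is then joined to $\Lambda^c$ by a branch which has already been built. Set
$$I_j=\big\lfloor2^j(r_{j+1}-r_j)/30\big\rfloor-2,\qquad h_i=r_{j+1}-30\,i\,2^{-j}.$$
Suppose $I_j\ge1$, and let $\sigma_i$ be the first time at which the walk has norm at most $h_i$. One step changes the norm by at most $1/w\le2^{-j}$.

For $1\le i\le I_j$, let $z$ be the position at time $\sigma_i$. The box $z+12B_{w_j}$ lies in $U_j$ and is disjoint from $\{\|x\|\le h_{i+1}\}$. The set $z+H_{w_j}$ contains a point of $\mathcal V_j$, whose branch leaves this box. By Lemma 4.2, the walk is stopped before $\sigma_{i+1}$ with conditional probability at least $c$.

At time $\sigma_{I_j+1}$ the walk is still outside $B_w$. It is therefore stopped at $0$ with probability at most $(1-c)^{I_j}\pi$. Since $I_j\ge2^{j/2}/120-3$, we conclude that
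$$\mathbb P(T\not\subset2B_w)\le C\pi\Big(1+\sum_{j\ge0}8^j(1-c)^{\max(I_j,0)}\Big)\le C\pi.$$
Multiplying by $G_\Lambda(0,0)$ proves the proposition. ∎

### 4.3 Proof of Theorem 1.4

Let $Y=|W\cap J_w|$. By (1.1) and Lemma 4.1, $\int Y\,d\nu\ge c\Phi(w)|J_w|$ for large $\Lambda$. Since $J_w$ is disjoint from $2B_w$, for any $\varepsilon>0$ we have
$$Y\le\varepsilon|J_w|\,1_{W\not\subset2B_w}+|J_w|\,1_{Y\ge\varepsilon|J_w|}.$$
Integrate, use Proposition 4.3, and take $\varepsilon$ to be a small absolute constant. This gives
$$\nu\big(Y\ge\varepsilon|J_w|\big)\ge c\Phi(w).$$

A wave counted here has radius at least $2L(w)$ and at least $cwL(w)$ sites. A wave contained in $2B_w$ has radius at most $3L(w)$ and at most $CwL(w)$ sites. Moreover
$$\Phi(w)=f_{1/2}\big(\lambda L(w)\big)\asymp f_{1/3}\big(\lambda^2wL(w)\big),$$
and $f_\theta(2u)\asymp f_\theta(u)$.

Choosing $L(w)\asymp r$, or $wL(w)\asymp s$, gives both estimates. When $r$ or $s$ is bounded by an absolute constant, use $w=1$ for the lower bound and the total mass of $\nu$ for the upper bound. ∎

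## Appendix A. Green function and capacity estimates

Run $S$ in continuous time with unit jump rate, which does not change $G$. Let $p_t$ be its law at time $t$, started from $0$.

Fourier inversion bounds $p_t(x)$ by the return probability of the symmetrised walk. That walk is genuinely $d$-dimensional, so $p_t(x)\le C(1+t)^{-d/2}$. The $m$-th moment of $|S_t-tv|$ is at most $C_m(1+t)^{m/2}$. If $S_t=x$, then the increment over one half of $[0,t]$ deviates from its mean by at least $|x-tv|/2$. Conditioning on that increment gives
$$p_t(x)\le C_m(1+t)^{-d/2}\Big(1+\frac{|x-tv|}{\sqrt{1+t}}\Big)^{-m}.\tag{A.1}$$
Taking $m=2$ and using $|x-tv|\ge|x_\parallel-\lambda t|$, we obtain
$$\int_\tau^{2\tau}p_t(x)\,dt\le C\tau^{-d/2}\min\big(\tau,\sqrt\tau/\lambda\big),\qquad\tau\ge\tfrac12.\tag{A.2}$$
For the rules (1.2), the symmetrised walk is simple random walk, and these constants are absolute.

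*Proof of the upper bounds in Lemma 4.1.* Summing (A.2) over $\tau=2^jw^2/2$, $j\ge0$, bounds the integral of $p_t(x)$ over $t\ge w^2/2$ by $C\Phi(w)$. With $w=1$ this gives the bound on $G(0,0)$.

If $x\notin B_w$ and $t\le w^2/2$, then $|x-tv|\ge w/2$. So (A.1) with $m=4$ gives
$$p_t(x)\le Cw^2\big(w+|x_\parallel-\lambda t|\big)^{-4}.$$
The integral of this over $[0,w^2/2]$ is at most $C\min(1,1/(\lambda w))\le C\Phi(w)$. ∎

*Proof of Lemma 3.1.* We return to discrete time, except when using (A.1) and (A.2).

(i) By Hoeffding's inequality, $S_k$ has level at most $v_1k/2$ with probability at most $e^{-ck}$. This gives the second bound. It also bounds the expected time spent at level $0$, and the first bound follows by the strong Markov property. For the third, take $\varepsilon_0=v_1/(2R)$ and note that $|S_k|\ge r$ requires $k\ge r/R$.

(ii) We first check that
$$G(0,x)\le C(1+|x|)^{-(d-1)/2}.\tag{A.3}$$
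We may assume that $|x|$ is large. For $t\le|x|/(2\lambda)$, (A.1) with $m=d+1$ gives $p_t(x)\le C|x|^{-(d+1)/2}$. For larger $t$, sum (A.2) over dyadic intervals. This proves (A.3).

Now pick a vertex of $\gamma$ with level in $((i-1)R,iR]$ for each $1\le i\le n/R$. Call the resulting set $K$. Its $i$-th and $j$-th points are at distance at least $|i-j|$. Summing (3.1) over $y\in K$ and using (A.3), we get
$$\lfloor n/R\rfloor\le\operatorname{Cap}(K)\max_{x\in K}\sum_{y\in K}G(x,y)\le C\operatorname{Cap}(K)\,\frac n{\kappa(n)}.$$
Monotonicity of the capacity gives the claim.

(iii) Let $S'$ be an independent copy of $S$, both started at $0$, and put
$$q(n)=P\big(S[0,n]\cap S'[1,\infty)=\emptyset\big).$$
An escape from $S_i$ must in particular avoid $S[i,n]$. Hence $E_0\operatorname{Cap}(S[0,n])\le\sum_{k=0}^nq(k)$. It suffices to show that $q(n)\le C\kappa(n)/n$, since $\sum_{k\le n}\kappa(k)/k\le C\kappa(n)$ in every dimension.

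Call $i$ a record time if the level of $S_i$ exceeds all earlier levels; time $0$ is a record time. Let $U(x)$ be the probability that $S_i=x$ for some record time $i\le n$. Let $\mathcal A_x$ be the event that $S_i=S'_j=x$ for respective record times $i,j\le n$, and that
$$S[i,i+n]\cap S'[j+1,\infty)=\emptyset.$$
By the Markov property, $P(\mathcal A_x)=U(x)^2q(n)$.

These events are disjoint. Indeed, distinct record points of $S$ have different levels, and the higher of two common record points would violate the avoidance condition at the lower one. Therefore
$$q(n)\sum_xU(x)^2\le1.$$

Let $m\le n$ be a sufficiently large power of $2$. Let $Z_m$ be the set of sites with level in $(v_1m/4,v_1m/2]$ and within distance $2R\sqrt m$ of the line $\mathbb Rv$. Then $|Z_m|\le Cm^{(d+1)/2}$.

By Kolmogorov's inequality, with probability at least $3/4$ we have $|S_k-kv|\le2R\sqrt m$ for all $k\le m$. On this event the walk has at least $cm$ record points in $Z_m$ by time $m$. The Cauchy–Schwarz inequality gives
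$$\sum_{x\in Z_m}U(x)^2\ge cm^{(3-d)/2}.$$
The sets $Z_m$ are disjoint, and $U(0)=1$. Summing over $m$ yields $\sum_xU(x)^2\ge cn/\kappa(n)$, as required. ∎

## Appendix B. A Beurling estimate uniform in the bias

*Proof of Lemma 4.2.* Take $z=0$ and use the coordinates $(-x_\parallel/L(w),\,x_\perp/w)$. In these coordinates $H_w=[3,5]\times[-1,1]$. Let $\gamma_\pm$ be the polygonal line through
$$(0,0),\quad(2,\pm3),\quad(6,\pm3),\quad(10,\mp3).$$
Say that a path from $0$ *follows* $\gamma_\pm$ if it is within uniform distance $1/4$ of it, up to reparametrisation.

A lattice path following $\gamma_+$ and one following $\gamma_-$ must meet near $(8,0)$. Up to this meeting, they form a closed curve inside $12B_w$ which winds around $H_w$. So $\Gamma$ shares a vertex with at least one of them. Consequently, either every lattice path following $\gamma_+$ meets $\Gamma$, or every lattice path following $\gamma_-$ does.

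It remains to bound below, for each sign, the probability that an initial segment of $\hat S$ follows $\gamma_\pm$. Let $A\ge1$ be a constant to be chosen.

Suppose first that $\lambda w\ge A$. The coordinate $\hat S_\perp$ is a centred walk with steps bounded by $1$ and variance $1/2$. By Donsker's theorem, for large $w$ its rescaled trajectory on $[0,10w^2]$ stays within $1/10$ of the function whose graph is $\gamma_\pm$, with probability at least an absolute constant $c_2>0$.

By Kolmogorov's inequality, the rescaled first coordinate stays within $1/10$ of $n/w^2$ on this interval, except with probability
$$Cw^2/L(w)^2\le C/A^2.$$
Fix $A$ so that this is at most $c_2/2$. For large $w$, the walk then follows $\gamma_\pm$ with probability at least $c_2/2$.

Suppose now that $\lambda w<A$, so that $1\le L(w)/w\le A$. By Donsker's theorem, for large $w$ the first $\lfloor w^2\rfloor$ steps of simple random walk follow $\gamma_\pm$ with probability at least $c(A)>0$. The bound is uniform, by compactness, in the ratio $L(w)/w$ and in the direction of $v$.

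Each such path has displacement at most $17Aw$. Its Girsanov factor in (1.4) is therefore at least $e^{-55A^2}$. So $\hat S$ follows $\gamma_\pm$ with probability at least $c(A)e^{-55A^2}$. ∎
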